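# A dichotomy for the Ising model and Max-Cut on minor-closed graph classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let B_k be the k×k grid with one extra vertex joined to its second row. We prove that these graphs are the only obstruction to tractability of the zero-field Ising model on minor-closed classes. If a class omits some B_k, then the partition function, exact sampling and Max-Cut take polynomial time. If it contains every B_k, then unweighted Max-Cut is NP-hard, the partition function is #P-hard, and approximate inference and sampling are intractable. This answers the tractability question of Likhosherstov, Maximov and Chertkov for all minor-closed classes, and settles Kamiński's problem on Max-Cut in H-minor-free graphs.

## 1. Introduction

For a graph G with positive rational edge weights λ_e, written in binary, let

$$Z(G;\lambda)=\sum_{\sigma\in\{\pm1\}^{V(G)}}\ \prod_{uv\in E(G):\ \sigma_u\ne\sigma_v}\lambda_{uv}.$$

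Up to an explicit factor, this is the zero-field Ising partition function with couplings −½ log λ_e. The normalized summands form the Gibbs distribution. Finding a ground state is the Max-Cut problem with signed weights. Likhosherstov, Maximov and Chertkov [14] ask which families of Ising models admit efficient exact inference and sampling.

### Previous results

- Planar graphs are tractable (Kasteleyn [13], Fisher [6], Hadlock [10]).
- So are graphs of bounded genus (Galluccio and Loebl [7], Tesler [21]). This includes Max-Cut with weights in unary [8].
- Max-Cut is polynomial on K₅-minor-free graphs (Barahona [2]), and on H-minor-free graphs when H can be drawn with one crossing (Kamiński [12]).
- Inference and sampling are polynomial on graphs glued from planar and bounded-size pieces along at most three vertices [14]. These include the K₅-minor-free and the K₃,₃-minor-free graphs.
- Max-Cut is NP-hard on apex graphs, those that become planar after deleting one vertex (Barahona [1, 2]). Hence it is hard on H-minor-free graphs whenever H is not apex.

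This leaves open the case of a general apex graph H. Kamiński [12] posed the completion of the dichotomy as an open problem.

For counting perfect matchings, Thilikos and Wiederrecht [22] proved a dichotomy on minor-closed classes, using a hardness result of Curticapean and Xia [4]. It does not transfer to the Ising model, since apex graphs are easy for matchings. Moreover, hardness of exact counting says nothing about ground states or sampling.

### New results

For k ≥ 3, let **B_k** be the k×k grid together with a vertex, the *apex*, adjacent to all vertices of the second row.

**Theorem 1.** Let 𝒞 be a minor-closed class of graphs.

**(A)** Suppose B_k ∉ 𝒞 for some k. For G ∈ 𝒞 one can compute Z(G;λ), sample exactly from the Gibbs distribution, and solve Max-Cut with signed integer weights given in unary. The time (expected time, for sampling) is f(k) times a fixed polynomial in the input size.

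**(B)** Suppose B_k ∈ 𝒞 for all k. Then on 𝒞:

1. Unweighted Max-Cut is NP-hard.
2. For every fixed positive rational λ ≠ 1, computing Z with all edge weights equal to λ is #P-hard.
3. For every fixed rational λ > 1, approximating this Z within a factor 2 is NP-hard. Unless NP = RP, no polynomial-time sampler comes within total variation distance 1/2 of the Gibbs distribution.

Part (A) rests on a new structure theorem. In a tree-decomposition, the *adhesion sets* of a bag are its intersections with the neighbouring bags. Its *torso* is the subgraph it induces, with each adhesion set made a clique. We write G/A for the simple graph obtained by identifying all vertices of A. The set A need not be connected.

**Theorem 2.** For every k there is c such that every B_k-minor-free graph has a rooted tree-decomposition in which each bag contains a set A with these properties:

- |A| ≤ c, and A contains the adhesion set shared with the parent.
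- After identifying A, the torso has Euler genus at most c and each of its adhesion sets has at most three vertices.

The decomposition can be found in time f(k)·|V(G)|^{O(1)}.

**Corollary 3.**

(a) If P ≠ NP, Max-Cut on H-minor-free graphs is polynomial if and only if H is a minor of some B_k. There are apex graphs H for which it is NP-hard.

(b) For every t, all tasks in Theorem 1(A) are polynomial on K_{3,t}-minor-free graphs.

(c) Finding a ground state of the square-lattice Ising model is strongly NP-hard even if the magnetic field acts only on the second row.

By contrast with (c), a field on the first row leaves the problem planar. Section 5 also gives a dichotomy for models with fields.

## 2. Two facts about B_k

**Lemma 4.** Let D be a plane graph with distinct vertices ℓ₀,…,ℓ_r in this order on its outer face. Identify some subset of them to one vertex. Split the remaining ones into consecutive groups and identify each group. The resulting graph is a minor of some B_k, and a model can be found in polynomial time.

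*Proof.* The graph D has a model in a grid of polynomial size in which the branch sets of ℓ₀,…,ℓ_r meet the top row in order. To obtain it, add a vertex adjacent to all ℓ_i, take a visibility representation [20] with this vertex as its top bar, and delete that bar.

Place this grid in rows 2,…,k of B_k. Use the apex to connect the first subset, and disjoint subpaths of row 1 to connect the groups. ∎

The *shallow vortex grid* S_t of [22] consists of t concentric cycles of length 4t, joined by 4t radial paths. The radial paths are divided into t blocks of four. In each block, the vertices 1,2,3,4 of the first cycle receive the extra edges 13 and 24.

**Lemma 5.** B_k is a minor of S_{k+1}.

*Proof.* Write 1′,…,4′ for the vertices of a block on the second cycle. In each of the first k blocks take the paths 1,3,3′,4′ and 1′,2′,2,4. They concatenate into two disjoint paths, each adjacent to the third cycle in each of these blocks. Contract one path to the apex, and contract the other blockwise to row 1. Contract cycles 3,…,k+1 blockwise to rows 2,…,k. ∎

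## 3. Hardness

Let Q be a graph with vertices 1,…,n and edges 1,…,m. Let (w_{ij}) be its signed incidence matrix, so each column has one entry +1 and one entry −1. For x ∈ {±1}ⁿ and y ∈ {±1}^m put

$$E(x,y)=\sum_{i,j}w_{ij}x_iy_j .$$

Suppose the maximum cut of Q has c edges and is attained by ν vectors x. Then

$$\min E=-2c,\quad\text{attained by exactly }\nu\,2^{m-c}\text{ pairs }(x,y).\tag{1}$$

Computing c is NP-hard, and computing ν is #P-hard [11].

We realize E by a planar system whose only nonplanar constraints lie along one side. The signal x_i travels horizontally in a wide bundle of strands. It crosses each vertical signal y_j at the price of four strands.

### 3.1 A flow problem

In a rectangle draw vertical lines V₁,…,V_m, numbered from left to right. Divide the rectangle into horizontal strips 1,…,n, numbered from bottom to top.

A *hairpin of length j* is a thin ⊃-shaped curve with both ends on the left side. It crosses each of V₁,…,V_j twice and turns just to the right of V_j. In each strip, stack 2m disjoint hairpins of lengths 1,2,…,m,m,…,2,1. Here is one strip for m = 2:

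```
        V1      V2
        |       |
  ----~-t-.     |
  ------o-'     |
  ------o-----~-t-.
  ------o-------o-'
  ------o-------o-.
  ------o-----~-b-'
  ------o-.     |
  ----~-b-'     |
        |       |
```

In strip i, call the highest and lowest crossings on V_j *outer*, and denote them t_{ij} and b_{ij}. The other crossings are *inner*. The crossings cut the curves into edges of three kinds.

- The tip of a hairpin and the segment of V_j between the ends of that tip form a *bigon*. Both *bigon edges* are directed from the inner crossing to the outer one.
- The other hairpin edges are *horizontal* and are directed to the right. A horizontal edge ending at an outer crossing is *twisted* (marked ~).
- The other edges of the V_j are *vertical* and are directed upward.

Give each edge a value f_e ∈ {±1}. Its *outflow* at its tail is f_e. Its outflow at its head is −f_e, except that for a twisted edge it is +f_e. Call f *admissible* if:

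- **(ice rule)** the four outflows at every crossing sum to zero;
- **(boundary rule)** in each strip i, the 4m edges meeting the left side have a common value x_i.

Put α_j = 5(m+1−j) for 0 ≤ j ≤ m. A bigon with tip e and segment e′ costs κ(2+f_e−f_{e′}). Here κ = α_j+w_{ij} for the bigon at t_{ij}, and κ = α_j for the bigon at b_{ij}. Let cost(f) be the sum over all bigons. Note that κ > 0 and

$$2+f_e-f_{e'}\ge|f_e+f_{e'}|,\quad\text{with equality unless }(f_e,f_{e'})=(1,-1).\tag{2}$$

Define the *canonical* assignment f^{x,y} as follows.

- Horizontal edges in strip i have value x_i.
- Vertical edges of V_j have value y_j.
- The two values in the bigon at t_{ij} sum to x_i+y_j, and those at b_{ij} sum to x_i−y_j. A zero sum is realized as (f_e,f_{e′}) = (−1,1).

This assignment is admissible. The outflows sum to x_i+y_j−(x_i+y_j) at t_{ij}, and to x_i−y_j−(x_i−y_j) at b_{ij}. At the inner ends of the two bigons they sum to the negatives of these expressions. At every other crossing, opposite edges cancel.

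Since |x_i ± y_j| = 1 ± x_iy_j and the w_{ij} sum to zero,

$$\operatorname{cost}(f^{x,y})=2n\sum_{j=1}^m\alpha_j+E(x,y).\tag{3}$$

**Lemma 6.** Let f be admissible, with values x on the left side and value y_j on the top edge of each V_j. Then cost(f) ≥ cost(f^{x,y}), with equality only for f = f^{x,y}.

*Proof.* Put π_{ij} = −∑_{i′≤i} w_{i′j}x_{i′} for 0 ≤ i ≤ n, so |π_{ij}| ≤ 2. Define a potential p:

| Point | Potential |
|---|---|
| b_{ij} | π_{i−1,j} |
| inner crossing on V_j in strip i | π_{i−1,j} + α_j x_i |
| t_{ij} | π_{ij} |
| left endpoint in strip i | α₀x_i |
| bottom endpoint of V_j | 0 |
| top endpoint of V_j | π_{nj} |

Let δ_e = p(tail)+p(head) for twisted edges, and δ_e = p(tail)−p(head) for all others. Then:

- δ_e = 0 on vertical edges.
- δ_e = κx_i on the edges of a bigon in strip i.
- δ_e x_i ≥ 1 on horizontal edges in strip i.

For the last statement, a horizontal edge ending on V_j starts on the left side or at an inner crossing of V_{j−1}. So δ_e x_i is at least α_{j−1}−α_j−4 = 1 if the edge is untwisted, and at least α_{j−1}−4 if it is twisted.

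The sum ∑δ_e f_e equals the sum over all points of potential times total outflow. By the ice rule only endpoints contribute, and the bottom endpoints have potential zero. So the sum is the same for f and f^{x,y}.

By (2), cost(f) is at least the sum of δ_e f_e over bigon edges. Equality holds for f^{x,y}, because x_i(x_i ± y_j) ≥ 0. Subtracting gives

$$\operatorname{cost}(f)-\operatorname{cost}(f^{x,y})\ \ge\ \sum_i\ \sum_{e\text{ horizontal in strip }i}\delta_e(x_i-f_e)\ \ge\ 0.$$

If the costs are equal, every horizontal edge has its canonical value and no bigon has values (1,−1). Applying the ice rule down each V_j from the top then gives f = f^{x,y}. ∎

### 3.2 From flows to spins

Let f⁰ be the canonical assignment with all x_i and y_j equal to 1. Put a spin on every face of the arrangement inside the rectangle. For an edge e between faces with spins s and s′, set

$$f_e=f^0_e\,ss'.$$

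By planar duality, this is a two-to-one map onto the assignments whose four outflows at each crossing have product 1. At each crossing of such an assignment, either the ice rule holds or all four outflows are equal.

We enforce the ice rule with a spin version of the standard free-fermion vertex gadget (cf. [5]). Fix a crossing. Let s₁,…,s₄ be the surrounding spins, indexed cyclically. Let o_l = o_l⁰s_l s_{l+1} be the outflow on the edge between s_l and s_{l+1}. Given a sign ε, choose signs η_l with η_lη_{l+1} = ε(−1)^l o_l⁰. This is possible because the four right-hand sides have product 1. Add a spin s at the crossing and put

$$g_l=\eta_l\,s\,s_l,\qquad P=\sum_{l=1}^4(1-g_l)(1-g_{l+1}).$$

Thus g_l g_{l+1} = ε(−1)^l o_l. The penalty P is a nonnegative integer, and it vanishes exactly when no two consecutive g_l equal −1. Flipping s negates g. There are three cases.

- If all outflows are equal, g is a rotation of (+,+,−,−). Both values of s give P > 0.
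- If o_l = −ε(−1)^l for all l, then g alternates. Both values of s give P = 0.
- Otherwise at least three entries of g agree. Exactly one value of s gives P = 0.

At a given crossing, at most one of the two alternating outflow patterns occurs in canonical assignments. Indeed, away from bigons opposite edges have opposite outflows, so neither pattern occurs. At an end of a bigon, the two bigon edges are consecutive, so alternation forces their values to be (−1,1). Choose ε so that the second case never occurs in a canonical assignment.

Let D be the plane graph with a vertex for each face and each crossing. Join two faces across every edge of the arrangement, and join each crossing to its four faces. For an integer K exceeding every possible cost, the function

$$\Phi=\operatorname{cost}+K\sum_{\text{crossings}}P$$

is a constant plus a zero-field Ising energy on D. Its couplings are integers of polynomial magnitude.

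Let ℓ₀,…,ℓ_{4mn} be the faces along the left side. They lie in this order on the outer face of D. The boundary rule says precisely that all even-indexed ℓ's have the same spin, and that within each strip all odd-indexed ℓ's have the same spin. Identify these sets of vertices, obtaining a graph D′. By Lemma 4, **D′ is a minor of some B_k.**

By Lemma 6 and (3), the minimum of Φ on D′ is 2n∑α_j + min E. Its minimizers correspond two-to-one to those of E. By (1), the ground-state energy determines c, and the number of ground states then determines ν.

### 3.3 Proof of Theorem 1(B)

Minimizing Φ is a Max-Cut problem on D′ with polynomially bounded integer weights u_e. Replacing edges by parallel paths can be done in D before the identifications. By Lemma 4, all graphs constructed below therefore lie in 𝒞.

**(1)** Replace e by u_e paths of length 3 if u_e ≥ 0, and by |u_e| paths of length 4 otherwise. A path of length 3 contributes at best 3 cut edges if its ends differ and 2 if they agree. For length 4 the numbers are 3 and 4. So the optimum changes by a known constant. Call this unweighted graph G₁.

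**(2)** A path of length 3 contributes 1+3λ² to Z if its ends agree, and 3λ+λ³ if they differ. The ratio of these contributions is

$$\mu=\frac{3\lambda+\lambda^3}{1+3\lambda^2}=1+\frac{(\lambda-1)^3}{1+3\lambda^2},$$

which is positive and different from 1.

Let M = 1+∑|u_e|. Put u′_e = u_e if u_e ≥ 0, and u′_e = M|u_e| otherwise. The u′-weight of a cut determines its u-weight. Replacing each e by t·u′_e paths of length 3 gives, up to a known factor, the partition function ∑_σ (μ^t)^{u′(cut σ)}. Interpolation from polynomially many values of t gives the number of cuts of each weight, and hence ν.

**(3)** Now μ > 1. Let N = |V(G₁)| and choose t = O(N) with μ^t ≥ 2^{N+3}. Replace each edge of G₁ by t paths of length 3. Up to a known factor, the partition function lies between μ^{t·OPT} and 2^N μ^{t·OPT}. A factor-2 approximation therefore determines OPT.

A Gibbs sample restricts to a maximum cut of G₁ with probability at least 7/8. A sampler within distance 1/2 would succeed with probability at least 3/8, giving NP = RP. ∎

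## 4. The structure theorem

### 4.1 Tools

**(T1) Thilikos–Wiederrecht [22].** For each t there are α and γ such that every S_t-minor-free graph has a tree-decomposition in which each torso has Euler genus at most γ after deleting at most α vertices. It can be found in time f(t)·n^{O(1)}.

**(T2) Marx–Seymour–Wollan [15].** For 1 ≤ r ≤ g there is K with the following property. Let 𝒯 be a tangle of order at least K, and let Y be a set of r vertices that is not contained in the small side of any separation in 𝒯 of order less than r. Then there is a g×g grid model in which each of the first r branch sets of the top row contains a vertex of Y.

**(T3) The two paths theorem [19].** Let u,v,w,a be distinct vertices, and suppose there are no disjoint u–w and v–a paths. Then there are disjoint, pairwise nonadjacent vertex sets L_i, avoiding these four vertices and with |N(L_i)| ≤ 3, that have the following property. Deleting every L_i and making every N(L_i) a clique gives a graph drawn in a disc with u,v,w,a on the boundary in this order. The sets can be found in polynomial time.

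**(T4) Wood–Linusson [23].** If a graph has no K₃ minor rooted at three given vertices, then deleting some vertex leaves at most one of the three in each component.

We also use standard facts about surfaces [16, 17]. Graphs of Euler genus at most γ form a minor-closed class, exclude K_{3,2γ+3}, and are χ-colourable for some χ = χ(γ). Their embeddings can be found in linear time for fixed γ. Euler genus is additive over components. It increases by at most 2 when two vertices are identified, and it decreases when a surface-nonseparating cycle of a minimum-genus embedding is deleted.

For W ⊆ V(G), let torso(G,W) be G[W] with N(K) made a clique for every component K of G−W. Given a set X, call a vertex set *light* if it contains at most half of X.

**Proposition 7.** For every k there is θ with the following property. Let G be B_k-minor-free and let X ⊆ V(G). Suppose that for every S with |S| ≤ θ, some component β(S) of G−S is not light. Then there are sets A′ ⊆ W ⊆ V(G), with |A′| ≤ θ−3, such that:

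1. every component K of G−W is light, and N(K) has at most three vertices after identifying A′;
2. torso(G,W)/A′ has Euler genus at most θ.

The proof occupies Sections 4.2–4.6. It shows that the neighbours of the vertices deleted in (T1) can essentially be covered by boundedly many faces, in the spirit of Böhme and Mohar [3].

Take α and γ from (T1) for S_{k+1}, which applies by Lemma 5. Choose m sufficiently large in terms of k, α and γ, and put h = 12m+3. Finally choose θ sufficiently large in terms of all these constants.

### 4.2 A 3-connected embedded torso

Consider disjoint sets A,U ⊆ V(G). A *flap* is a component K of G−A−U, and its *attachments* are ∂K = N(K)∖A. Let T = torso(G−A,U). We maintain that **all flaps are light**.

Initially, take a bag from (T1) whose deletion leaves only light components. Every tree-decomposition has such a bag. Let A be its set of at most α deleted vertices, and let U be the rest of the bag. Then T has Euler genus at most γ.

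For S ⊆ U with |A|+|S| ≤ θ, put

$$b(S)=\beta(A\cup S)\cap U.$$

This set is nonempty because flaps are light, and it is a component of T−S. If S ⊆ S′, then b(S′) ⊆ b(S). Nonemptiness also shows that |A|+|U| > θ.

If T−S is disconnected, *reducing at S* means replacing U by b(S)∪S. Each newly created flap avoids β(A∪S), so it is light, and its attachments lie in S. We now modify A and U in three phases.

*Phase 1.* If a clique of size at most 3, possibly empty, separates T, reduce at it. Otherwise take a minimum-genus embedding of T. If some triangle does not separate the surface, move its vertices from U to A. Repeat while either step applies. The first step does not increase the genus and the second decreases it. So at the end |A| ≤ α+3γ.

Every triangle now separates the surface but not T, and hence bounds a face. In any K₄ subgraph, the three edges at each vertex would be pairwise consecutive in the embedding. This would force T = K₄, whereas U is large. Thus every flap has at most three attachments.

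Call a triple of the form Δ = ∂K a *cell*. Let G_Δ consist of Δ, all flaps with attachment set Δ, and the edges of G−A incident with those flaps. Let T* be G[U] together with an edge for each flap with two attachments and a three-edge star with leaves Δ for each cell Δ. Since triangles bound faces, T* has Euler genus at most γ.

*Phase 2.* If G_Δ has no K₃ minor rooted at Δ, take the vertex given by (T4). It is not in Δ, since a flap connects any two vertices of Δ. Add it to U. The resulting flaps have at most two attachments. The new T* is a subgraph of the old one, up to parallel edges, with the added vertex as the centre of the star.

*Phase 3.* While T has a separator of size at most 2, reduce at one of minimum size. Surviving cells keep their graphs G_Δ, and no new cells appear. The only possible new edge of T* joins the two vertices of the separator. In that case T was 2-connected, so this edge is obtained by contracting a path through the discarded part. The genus of T* does not increase.

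Now fix A and U. The graph T is 3-connected, and every G_Δ has a K₃ minor rooted at Δ.

Embed T* cellularly in a surface Σ of Euler genus at most γ. Replace each star by three *private edges* drawn closely around it, so that they bound a triangular face. This gives an embedded multigraph H whose underlying simple graph is T. Let H⁺ be H with a new vertex in every face, joined to all corners of that face.

### 4.3 A rank function

For Y ⊆ U, let ρ(Y) be the least size of a set S ⊆ U with Y∩b(S) = ∅, truncated at h. This is a matroid rank function, a version of the tangle matroid of [18].

Only submodularity needs checking, and by monotonicity only for sets Y,Y′ of rank below h. Let S,S′ attain their ranks. Put D = b(S)∩b(S′) and D′ = b(S)∪b(S′). Their neighbourhoods in T lie in S∪S′, and |N(D)|+|N(D′)| ≤ |S|+|S′|. Both D and D′ contain b(S∪S′), so b(N(D)) ⊆ D and b(N(D′)) ⊆ D′. Since Y∪Y′ misses D and Y∩Y′ misses D′, submodularity follows.

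Write cl for closure in this matroid. If S attains ρ(Y) < h for a closed set Y, then Y = U∖b(S).

**Lemma 8.** For every Y ⊆ U with |Y| ≤ 3m there is a set J(Y) ⊆ U of size at most 7|Y| with the following property. Whenever ρ(Y∪P) ≤ ρ(Y)+2, some S with |S| ≤ 2 satisfies P∩b(J(Y)∪S) = ∅.

*Proof.* Put Y₀ = Y. For i = 0,1,2, choose C_i of size ρ(Y_i) with cl(Y_i) = U∖b(C_i). By minimality, each z ∈ C_i has a neighbour z′ ∈ b(C_i). Put Y_{i+1} = Y_i ∪ {z′ : z ∈ C_i}. Then |C_i| ≤ 2^i|Y|. Let J(Y) = C₀∪C₁∪C₂.

Given P, put d_i = ρ(Y_i∪P)−ρ(Y_i), so d_i ≤ 2. For i ≤ 2, choose S_i of size |C_i|+d_i < h with cl(Y_i∪P) = U∖b(S_i).

If C_i ⊆ S_i, take S = S_i∖C_i. Otherwise pick z ∈ C_i∖S_i. It lies outside S_i∪b(S_i), so z′ ∉ b(S_i). Thus z′ lies in cl(Y_i∪P) but not in cl(Y_i), and so d_{i+1} < d_i. This cannot happen three times. ∎

### 4.4 Roots

Call a flap *charged* if it has a neighbour in A. There are two kinds of *root*.

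- A *vertex root* is a vertex of U that has a neighbour in A, or is an attachment of a charged flap with at most two attachments.
- A *cell root* is a cell that is the attachment set of a charged flap.

For a cell root Δ = {u,v,w}, form G_Δ⁺ by adding a vertex a adjacent to those vertices of G_Δ−Δ that have neighbours in A. The private edge uw is *closed* if G_Δ⁺ has disjoint u–w and v–a paths, and *open* otherwise.

Each root has a core, ports and faces:

| Root | Core | Ports P(r) | Faces |
|---|---|---|---|
| vertex r | {r} | N_H(r) | all faces incident with r |
| cell Δ | Δ | Δ | the faces outside its triangle along its open edges |

The *zone* of a root consists of its core and all vertices on its faces. It contains the ports.

We greedily select roots r₁,r₂,… and disjoint triples Y_i ⊆ P(r_i) whose union Y is independent in the matroid. We also maintain a growing set J, initially any one vertex of U.

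Suppose some root r has zone disjoint from J and satisfies ρ(Y∪P(r)) ≥ |Y|+3. Select it as the next root r_t, and extend Y by three of its ports, preserving independence. Then add to J:

- the core of r_t;
- the set J(Y) of Lemma 8;
- one vertex z_{it} common to the zones of r_i and r_t, for each i < t for which these zones meet.

Stop when there is no such root.

### 4.5 Few roots are selected

**Lemma 9.** The process stops before m roots have been selected.

*Proof.* Suppose it selects m roots. We discard roots in several steps and then find a B_k minor. The number that remain tends to infinity with m.

**Disjoint zones.** Let Ω_t consist of the core of r_t and the vertices of H⁺ representing its faces. The sets Ω_t ∪ {z_{it} : i < t} are connected in H⁺.

They are also disjoint. The vertices of H in the t-th set enter J exactly at step t. A face shared by r_i and r_t, with i < t, would put a core vertex of r_i in the zone of r_t.

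Two of these sets are adjacent whenever the corresponding zones meet. So the intersection graph of the zones is a minor of H⁺ and is χ-colourable. Keep a 1/χ fraction of the roots, with pairwise disjoint zones.

**A grid avoiding the zones.** Orient each separation of T of order less than (θ−|A|)/3 towards b(S), where S is its separator. This is a tangle, since three small sides all miss b(S₁∪S₂∪S₃). Apply (T2) to the independent union of the remaining triples, with g large in terms of m, k and γ. Each chosen port owns a column of the grid. Discard the root owning the first column. The last column is unowned.

Choose a long band of consecutive rows below the top row that contains no core vertex. Each Ω_i is adjacent to branch sets outside the first and last columns in at most 2γ+2 rows of the band. Otherwise choose such a branch set in each of 2γ+3 rows. Join the parts of these rows to their left through the first column, and the parts to their right through the last column. Together with Ω_i, this gives a K_{3,2γ+3} minor of H⁺.

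For large g we can therefore choose k consecutive rows of the band which, without the first and last columns, avoid every zone. Call this grid model Γ.

**Legs.** Run a path from each chosen port down its column to the top row of Γ. These *legs* are disjoint, and each meets Γ only in its last vertex, its *foot*.

If a vertex root lies on one of its own legs, shorten that leg to start just after the root. Each vertex root lies on at most one leg. The graph recording which roots lie on legs of other roots thus has an orientation of outdegree at most 1, so it is 3-colourable. Keep a third of the roots, with no such conflicts.

Let Q_i consist of the core and the three legs of r_i, without the feet. The sets Q_i∪Ω_i are disjoint and connected in H⁺. Keep a 1/χ fraction for which they are pairwise nonadjacent. Now the zone of each root also avoids the legs of all other roots.

Let p_i < p_i′ < p_i″ be the columns of the feet of r_i. Call its legs left, middle and right accordingly.

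**Passing to G.** Form a minor G′ of G as follows. For each cell other than the remaining cell roots, contract G_Δ to a triangle on Δ. Contract each flap with one or two attachments into an attachment, choosing a remaining vertex root if there is one. There cannot be two, since remaining vertex roots are nonadjacent in H.

Up to parallel edges, G′ contains all of H except the private edges of the remaining cell roots. These edges are used by neither the legs nor Γ. The graph G′ also contains A and the flaps of the remaining cell roots. Each remaining vertex root has a neighbour in A in G′.

For m large, either |A|k² of the intervals [p_i,p_i″] have a common point, or |A|k+γ of them are pairwise disjoint.

**Case 1: a common point.** Split Γ between two columns, with all these p_i on the left and all these p_i″ on the right. Let R_i be Q_i, together with the flaps of r_i if it is a cell. The R_i are disjoint connected sets in G′, each adjacent to A and to its left and right feet.

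By the pigeonhole principle and the Erdős–Szekeres theorem, k of them have a common neighbour a ∈ A and have p_i″ monotone in p_i. Cut the left part of the top row of Γ into k paths, one for each left foot. These form row 1. Contract the columns of the right part into k groups, one for each right foot, and contract each R_i into its right foot. This gives rows 2,…,k. With apex a, we have a B_k minor.

**Case 2: disjoint intervals.** We claim that for all but γ of these roots, G′ contains:

- a path P_i from the left foot to the right foot;
- a connected set R_i, disjoint from P_i, that contains the middle foot and is adjacent to A.

Both will lie within the legs, zone and cell flaps of r_i, so they are disjoint for different i.

Let u,v,w be the starts of the left, middle and right legs. If r_i is a cell and uw is closed, the claim follows from the definition of a closed edge.

Otherwise modify the drawing of H. For a vertex root, delete all its edges except one to each of u,v,w. For a cell root, replace its private triangle by a star. In both cases we obtain a vertex o of degree three with neighbours u,v,w. Let F be the face containing the angle uow. All vertices on its boundary, other than o, lie in the zone of r_i.

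Suppose the boundary of F misses the middle leg. Then F contains neither of the other two angles at o. Its boundary walk therefore gives a u–w path avoiding o and the middle leg. This path lies in G′, and with the outer legs it gives P_i. For R_i take the middle leg together with the vertex root, or together with a charged flap of the cell.

Suppose instead that a vertex y of the middle leg lies on the boundary of F. It is not the foot. Draw a small circle around o, meeting its edges at u′,v′,w′, and choose a point x on the arc u′w′ inside F. Join x to o inside the circle, and to y through F outside the circle. We obtain a wheel with hub o and rim u′v′w′x, together with two disjoint diagonals:

- v′ to x, along the middle leg and through y;
- u′ to w′, along the outer legs and the top row of Γ.

This is a subdivision of K₅ drawn in Σ. These subdivisions are disjoint for different i, so there are at most γ of them. The claim follows.

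Choose k roots satisfying the claim whose sets R_i have a common neighbour a ∈ A. Number them from left to right. The i-th branch set of row 1 consists of P_i and the top row of Γ in columns p_i,…,p_i′−1 and, for i < k, in columns p_i″,…,p_{i+1}−1. Consecutive such sets are adjacent, and the i-th is adjacent to the branch set of the middle foot.

Contract the columns in rows 2,…,k of Γ into k groups, one for each p_i′. Contract R_i and the branch set of its foot into row 2. With apex a, this is again a B_k minor, a contradiction. ∎

### 4.6 Completing the proof of Proposition 7

Let J be the final set. Its size is bounded in terms of m.

A *pocket* is a nonempty connected set F ⊆ U∖J with |N_H(F)∖J| ≤ 2 and F ≠ b(J∪N_H(F)).

Suppose two pockets F,F′ meet or are adjacent, and neither contains the other. Then each contains a vertex of the other's neighbourhood. So F∪F′ has at most two neighbours outside J. It also misses b(J∪N_H(F)∪N_H(F′)), and is therefore a pocket.

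Thus the maximal pockets are disjoint and nonadjacent. Each has a neighbour in J, because T is 3-connected. Let U′ be U with all pockets removed.

**Claim.** If the core of a root r lies in U′, then its zone meets J.

Otherwise the stopping rule and Lemma 8 give a set S with |S| ≤ 2 and P(r)∩b(J∪S) = ∅. If r is a cell, one of its vertices is outside S and hence lies in a pocket.

If r is a vertex, it has at least three neighbours, so one lies outside J∪S. Hence r ∉ b(J∪S). Since r has no neighbour in b(J∪S), removing r from S does not change that component. So r lies in a pocket. Both cases contradict the hypothesis, which proves the claim.

Call a face *special* if it is incident with J. By the claim, every vertex root in U′ lies on a special face. Every cell root Δ = {u,v,w} contained in U′∖J has an open edge, say uw, along a special face. Apply (T3) to G_Δ⁺, and call this cell *flattened*.

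Let W consist of A, U′, and the vertices of G that survive in the disc drawings of the flattened cells. Put A′ = A∪J. Construct a graph in Σ from H⁺ as follows.

1. Delete the vertices of all nonspecial faces.
2. For each flattened cell, delete its private edge uw. Insert its disc drawing in the quadrilateral formed by u,v,w and the special face vertex, which plays the role of a. These quadrilaterals have disjoint interiors.
3. Contract each maximal pocket to a vertex. Keep one edge from it to J and one to each of its at most two neighbours in U′∖J. Replace this vertex by a clique on those neighbours. As there are at most three, the graph remains embedded.
4. Contract each special face vertex into a neighbour in J.

Now identify J. The resulting graph H′ has Euler genus at most γ+2|J|. It contains G[W]/A′, since vertex roots in U′ lie on special faces.

It remains to check that each component of G−W is light, and that its neighbourhood becomes a clique of size at most three in H′. There are three types of component.

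- *An old flap outside the flattened cells, with all attachments in U′.* Its attachments form a clique. If it is charged and has at most two attachments, they are vertex roots, so each is equal or adjacent to the identified vertex. If it is charged and has three attachments, one of them is in J.
- *A maximal pocket F together with the flaps attached to it.* It avoids β(A∪J∪N_H(F)), so it is light. Step 3 supplies the clique.
- *A component of a set L_i from (T3).* It lies in an old flap, so it is light. Step 2 supplies the clique.

This proves Proposition 7. ∎

**Running time.** When |X| is bounded in terms of k, the construction takes time f(k)·n^{O(1)}. To compute ρ(Y) and a set attaining it, try each X′ ⊆ X∖A with |X′| > |X|/2, and find a minimum subset of U∖X′ separating Y from X′ in G−A. The other steps use (T1), (T3), embeddings in bounded genus, and enumeration of vertex sets of size at most three. Theorem (T2) is needed only for the analysis.

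### 4.7 Proof of Theorem 2

We use the usual recursion of [18]. Given G and X with |X| ≤ 4θ, we construct a decomposition whose root set A contains X. If |V(G)| ≤ 4θ, use one bag with A = V(G). Otherwise enlarge X to size 4θ.

For each partition of X into two parts of size at most 2|X|/3, test whether a set S of at most θ vertices separates the parts. The set S may meet X. If one does, take X∪S as both the root bag and its set A.

If none does, the hypothesis of Proposition 7 holds. Indeed, if all components of some G−S with |S| ≤ θ were light, these components and the vertices of S could be grouped to give such a partition. Take W∪X as the root bag. Let its set A consist of A′, X, and N(K) for every component K of G−W that meets X. This identifies at most 4|X| further vertices, so the genus stays bounded. Each component outside the bag is either a component of G−W or has all its neighbours in A.

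In both cases, every component K outside the root bag has |N(K)| < 4θ. The bound is 8θ/3+θ in the first case and 2θ+θ in the second. Recurse on G[K∪N(K)] with X = N(K). Each child bag contains a vertex outside its parent bag, so there are at most |V(G)| bags. ∎

## 5. Algorithms and consequences

### Proof of Theorem 1(A)

**Partition function.** Write λ_e = a_e/b_e with positive integers a_e,b_e. Give e weight a_e when cut and b_e otherwise. This rescales Z by a known integer.

Take the decomposition of Theorem 2, and assign each edge to the highest bag containing it. Working upward, compute for each node the partition function of its subtree, conditioned on each assignment to its parent adhesion set. These tables are invariant under flipping all spins. Their entries are positive integers of polynomial bit length.

At a node with set A, enumerate τ ∈ {±1}^A and substitute σ_v = τ_vσ_a for v ∈ A, where σ_a is a single new spin. Each child table becomes a positive, flip-invariant function of at most three spins. These spins form a clique in the identified torso.

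As observed in [14], such a function is a product of pair interactions. For three spins, let φ₀ be its value when all agree, and φ_i its value when only spin i differs. Use the constant φ₀ and the cut weights

$$\lambda_{ij}=\sqrt{\frac{\varphi_i\varphi_j}{\varphi_0\varphi_l}},\qquad\{i,j,l\}=\{1,2,3\}.$$

The cases with fewer spins are immediate.

We now have a zero-field model on a graph of Euler genus at most c. For rational weights, its partition function is computable in time f(c) times a fixed polynomial [6, 7, 21]. Half of it is the contribution of τ, and summing the appropriate contributions gives the table. All terms are positive and the entries are integers. So it suffices to approximate the square roots to polynomially many bits and round the results.

**Sampling.** For an edge uv, the probability that σ_u = σ_v is Z(G/uv)/Z(G), where the weights of parallel edges are multiplied. Draw σ_uσ_v with this rational probability and substitute σ_v = ±σ_u. Up to a constant factor, the conditioned model is a zero-field model on G/uv, which is again B_k-minor-free. Repeat until no edges remain, and choose the remaining spins uniformly.

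**Max-Cut.** For weights u_e on an n-vertex graph, put λ_e = 2^{(n+1)u_e}. The optimum is ⌊log₂Z/(n+1)⌋. The same contractions recover an optimal cut. ∎

### Proof of Corollary 3

(a) The H-minor-free graphs omit B_k exactly when H is a minor of B_k, so Theorem 1 gives the criterion. For the second statement, S_t is a planar graph with one vortex of bounded width. Minors of such graphs have treewidth bounded in terms of their diameter [9]. By Lemma 5, a large grid with a universal vertex is therefore a minor of no B_k.

(b) Contract row 1 of B_t to one vertex and rows 3,…,t to another. Together with the apex and row 2, they give K_{3,t}.

(c) Use Lemma 4 to find a model of D′ in B_k. Give the edges inside branch sets large ferromagnetic couplings, and unused edges coupling zero. Fixing the spin of the apex turns its edges into a field on the second row. All numbers are polynomially bounded. ∎

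### Models with fields

Consider pairs (G,R), where arbitrary fields are allowed on R ⊆ V(G). A *rooted minor* is obtained by deleting vertices or edges, shrinking R, and contracting edges. A contracted vertex belongs to R if either end did.

**Corollary 10.** Let a class of pairs be closed under rooted minors. Suppose that for some k it omits both (B_k,∅) and the k×k grid with R equal to its second row. Then the tasks of Theorem 1(A), with fields on R, take polynomial time. Otherwise finding ground states is NP-hard.

*Proof.* If there is no such k, the class contains all members of one of the two sequences. Theorem 1(B) or Corollary 3(c) then applies.

Suppose it omits both. Represent the fields by a new vertex a adjacent to R. By Theorem 1(A), it suffices to show that G+a has no B_{k²} minor. Suppose it has a model of one.

If a is not in the branch set Q of the apex, it lies in at most one column. Then k consecutive columns avoiding a give a B_k minor of G.

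If a ∈ Q, every second-row branch set is adjacent to a or to a component of Q−a. A component adjacent to k of them gives a B_k minor of G. Otherwise we can choose k of them so that each either contains a vertex of R or is adjacent to its own component of Q−a. Every such component meets R. Contracting these components into row 2, and the columns into k groups, gives the grid rooted at its second row.

Each outcome is a contradiction. ∎

## References

1. F. Barahona, On the computational complexity of Ising spin glass models, *J. Phys. A* 15 (1982).
2. F. Barahona, The max-cut problem on graphs not contractible to K₅, *Oper. Res. Lett.* 2 (1983).
3. T. Böhme and B. Mohar, Labeled K_{2,t} minors in plane graphs, *J. Combin. Theory B* 84 (2002).
4. R. Curticapean and M. Xia, Parameterizing the permanent: hardness for fixed excluded minors, *SOSA* 2022.
5. C. Fan and F. Y. Wu, General lattice model of phase transitions, *Phys. Rev. B* 2 (1970).
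6. M. E. Fisher, On the dimer solution of planar Ising models, *J. Math. Phys.* 7 (1966).
7. A. Galluccio and M. Loebl, On the theory of Pfaffian orientations I, II, *Electron. J. Combin.* 6 (1999).
8. A. Galluccio, M. Loebl and J. Vondrák, Optimization via enumeration: a new algorithm for the max cut problem, *Math. Program.* 90 (2001).
9. M. Grohe, Local tree-width, excluded minors, and approximation algorithms, *Combinatorica* 23 (2003).
10. F. Hadlock, Finding a maximum cut of a planar graph in polynomial time, *SIAM J. Comput.* 4 (1975).
11. M. Jerrum and A. Sinclair, Polynomial-time approximation algorithms for the Ising model, *SIAM J. Comput.* 22 (1993).
12. M. Kamiński, Max-Cut and containment relations in graphs, *WG* 2010, LNCS 6410.
13. P. W. Kasteleyn, Dimer statistics and phase transitions, *J. Math. Phys.* 4 (1963).
14. V. Likhosherstov, Y. Maximov and M. Chertkov, Tractable minor-free generalization of planar zero-field Ising models, arXiv:1910.11142.
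15. D. Marx, P. Seymour and P. Wollan, Rooted grid minors, *J. Combin. Theory B* 122 (2017); arXiv:1307.8138.
16. B. Mohar, A linear time algorithm for embedding graphs in an arbitrary surface, *SIAM J. Discrete Math.* 12 (1999).
17. B. Mohar and C. Thomassen, *Graphs on Surfaces*, Johns Hopkins University Press, 2001.
18. N. Robertson and P. Seymour, Graph minors X. Obstructions to tree-decomposition, *J. Combin. Theory B* 52 (1991).
19. P. Seymour, Disjoint paths in graphs, *Discrete Math.* 29 (1980).
20. R. Tamassia and I. Tollis, A unified approach to visibility representations of planar graphs, *Discrete Comput. Geom.* 1 (1986).
21. G. Tesler, Matchings in graphs on non-orientable surfaces, *J. Combin. Theory B* 78 (2000).
22. D. M. Thilikos and S. Wiederrecht, Killing a vortex, *J. ACM* 71 (2024); arXiv:2207.04923.
23. D. R. Wood and S. Linusson, Thomassen's choosability argument revisited, *SIAM J. Discrete Math.* 24 (2010); arXiv:1005.5194.
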